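# Minimax Posterior Consistency for an Elliptic Inverse Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the recovery of the coefficient $a$ in $-\nabla\cdot(a\nabla p)=f$ from the solution $p$, observed in Gaussian white noise of size $n^{-1/2}$. The domain is any bounded smooth domain of dimension $d\ge2$, and the source $f$ is any smooth positive function. On all sufficiently large balls of $H^\alpha$, $\alpha>1+d/2$, we show that the minimax rate in $L^2$ is $(\log n/n)^{\alpha/(2\alpha+3+d)}$. On all sufficiently large balls of $C^\alpha$, with $\alpha>1$ not an integer, the minimax rate in $L^\infty$ is $(\log n/n)^{\alpha/(2\alpha+4+d)}$. Both rates are attained by posterior distributions.

For $\alpha>d+4$, the $L^2$-rate is also attained with a rescaled log-Gaussian prior. Moreover, we find the best $L^\infty$-rate that follows from a uniform Hölder bound and a small ball condition on the prior.

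## 1. Introduction

In groundwater modelling, the permeability $a$ of a medium has to be inferred from the pressure $p$. The two are linked by
$$-\nabla\cdot(a\nabla p)=f\ \text{ in }D,\qquad p=0\ \text{ on }\partial D.\tag{1.1}$$
A Bayesian analysis places a prior on $a$ and conditions it on noisy values of $p$. The method is justified if the posterior concentrates at the coefficient that generated the data. It is efficient if no other procedure converges faster.

Vollmer [1] obtained the first rates for this problem by combining a regression result for $p$ with Richter's stability estimate [2]. Later work kept these two steps and optimised the first. For $a\in H^\alpha$ this gives the $L^2$-rate $n^{-(\alpha-1)/(2\alpha+2+d)}$, due to Nickl, van de Geer and Wang [3]. Gaussian priors were treated in [4, 5]. To our knowledge, the rate of [3] has remained the best one on full Sobolev balls, see [6, 7, 8].

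Reiß and Wang [9] recently showed that this rate can be improved locally. They determined the $L^2$-rate, up to logarithms, on small Hölder–Zygmund balls around a constant coefficient when $D$ is a ball. We know their work only through the accounts in [8, 10], and we claim no priority for the exponent in that setting. Giordano and Szabó [8] ask whether the faster rate extends to full smoothness classes, and whether their Bayesian methods attain it. Linear functionals of $a$ are studied in [10, 11].

In this article we determine the minimax rates on full classes, including the logarithms, and construct posteriors that attain them. We impose no condition on the critical points of $p$ or on the boundary values of $a$.

The exponent has a simple explanation. A perturbation of $a$ with wavelength $t$ is usually damped by a factor $t$ in the pressure. It is damped by $t^2$ if it is almost constant along streamlines, and there are about $t^{1-d}$ such modes. They produce a variance $n^{-1}t^{-3-d}$, which has to be balanced against a squared bias $t^{2\alpha}$. A ridge of critical points multiplies their number by $\log(1/t)$.

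Several of our tools are adapted from elsewhere. The commutator estimates are versions of those of Friedrichs [12] and Constantin, E and Titi [13]. Priors defined through the pressure were proposed in [6], rescaled Gaussian priors come from [14, 4], and tests based on concentration from [15].

### Structure of this Article

Section 2 contains the setting and the main results. In Section 3 we derive stability estimates. Posterior consistency is proved in Section 4 and the lower bounds in Section 5. Section 6 lists what remains open. The appendices contain standard tools and the proof for log-Gaussian priors.

## 2. Preliminaries and Exposition of the Results

### 2.1. Posterior Consistency for the Elliptic Inverse Problem

Let $D\subset\mathbb R^d$, $d\ge2$, be a bounded smooth domain with outer normal $\nu$. Let $f$ be smooth and positive on $\bar D$. For a positive $a\in C(\bar D)$, we denote the weak solution of (1.1) by $p_a$. The data are
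$$y=p^\dagger+n^{-1/2}\xi,\qquad p^\dagger=p_{a^\dagger},$$
where $\xi$ is white noise on $L^2(D)$ unless stated otherwise. Write $\|\cdot\|$ for the $L^2(D)$-norm. A prior $\mu_0$, which may depend on $n$, gives the posterior
$$\frac{d\mu^y}{d\mu_0}\propto e^{\ell},\qquad \ell(a)=-\frac n2\|p_a-p^\dagger\|^2+\sqrt n\,\langle\xi,p_a-p^\dagger\rangle .$$

We use the classes
$$\mathcal H^\alpha(R)=\{a:\|\log a\|_{H^\alpha(D)}\le R\},\qquad \mathcal C^\alpha(R)=\{a:\|\log a\|_{C^\alpha(\bar D)}\le R\}.$$
For the first we always assume $\alpha>1+d/2$. For the second we always assume $\alpha>1$ and $\alpha\notin\mathbb N$.

**Definition.** The posterior is *consistent with rate* $r_n$ in a norm $\|\cdot\|_Y$ on a class $\mathcal A$ if, for some $M$,
$$\sup_{a^\dagger\in\mathcal A}\mathbb E\,\mu^y\big(\|a-a^\dagger\|_Y>Mr_n\big)\to0.$$
We call $r_n$ a *lower rate* if, for some $c>0$,
$$\liminf_n\ \inf_{\hat a}\ \sup_{a\in\mathcal A}\mathbb P_a\big(\|\hat a-a\|_Y\ge cr_n\big)>0,$$
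where the infimum is over all estimators.

A consistent posterior yields an estimator with the same rate, namely the centre of a nearly smallest ball of posterior mass at least $2/3$. A sequence with both properties is therefore the minimax rate.

### 2.2. Main Results

The geometry of the flow enters through
$$I_t(a)=\int_D\frac{dx}{t+|\nabla p_a(x)|}.$$
Lemma 3.4 shows that $I_t\lesssim\log(1/t)$ on both classes. For the $L^2$-results we choose a length $t=t_n$ and define $r_n$ by
$$1\le nt^{2\alpha+3+d}\le\log n,\qquad r_n(a^\dagger)^2=t^{2\alpha}+n^{-1}t^{-3-d}I_t(a^\dagger).\tag{2.1}$$
The largest admissible $t$ gives $r_n\lesssim(\log n/n)^{\alpha/(2\alpha+3+d)}$.

**Theorem 2.1.** *The priors of Section 4.2, which do not depend on $R$, have the following properties for every $R>0$.*

1. *With $t$ as in (2.1), the posterior is consistent in $L^2$ on $\mathcal H^\alpha(R)$ with rate $r_n(a^\dagger)$.*
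2. *With $t=(\log n/n)^{1/(2\alpha+4+d)}$, the posterior is consistent in $L^\infty$ on $\mathcal C^\alpha(R)$ with rate $t^\alpha$.*

*Conversely:*

3. *For $R\ge R_0(D,f,\alpha)$, the sequence $(\log n/n)^{\alpha/(2\alpha+3+d)}$ is a lower rate in $L^2$ on $\mathcal H^\alpha(R)$, and $(\log n/n)^{\alpha/(2\alpha+4+d)}$ is a lower rate in $L^\infty$ on $\mathcal C^\alpha(R)$.*
4. *For every $R>0$, the sequence $n^{-\alpha/(2\alpha+3+d)}$ is a lower rate in $L^2$ on both classes. This remains true if $a=1$ is known outside a given ball in $D$.*

**Remark 1.** Suppose that the pressure for $a\equiv1$ has only nondegenerate critical points. Then $I_t$ is uniformly bounded on $\mathcal H^\alpha(R)$ for small $R$. By parts 1 and 4, the minimax rate on such balls is exactly $n^{-\alpha/(2\alpha+3+d)}$.

The priors in Theorem 2.1 are defined through the pressure. For smoother truths, the customary priors on $\log a$ do equally well.

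**Theorem 2.2.** *Let $\alpha>d+4$. Let $\theta'$ be a centred Gaussian element of $L^2(D)$ whose Cameron–Martin space $\mathbb H$ embeds continuously in $H^\alpha(D)$. With $t$ as in (2.1), let $\mu_0$ be the law of*
$$a=\exp(\tau\theta'),\qquad \tau=(nt^{2\alpha+4})^{-1/2}.$$
*Then, for every $R$, the posterior is consistent in $L^2$ on $\{\|\log a^\dagger\|_{\mathbb H}\le R\}$ with rate $r_n(a^\dagger)$.*

A Whittle–Matérn field restricted to $D$ has $\mathbb H=H^\alpha(D)$ and thus attains the minimax rate. The cut-off fields of [4] are also covered. Up to a logarithm, $\tau=n^{-(d-1)/(4\alpha+6+2d)}$, which shrinks less than the factor $n^{-d/(4\alpha+4+2d)}$ used in [4].

Our last result concerns the priors and the coloured noise of [1].

**Theorem 2.3.** *Let $\xi$ be centred Gaussian noise whose Cameron–Martin space $\mathcal E$ embeds continuously in $H^r(D)$, where $0\le r\ne2+d/2$. Put $\kappa=(2+d/2-r)_+$. Suppose that $a^\dagger\in\mathcal C^\alpha(R)$, and that $a\in\mathcal C^\alpha(R)$ and $p_a-p^\dagger\in\mathcal E$ for $\mu_0$-a.e. $a$. If $\epsilon_n\to0$, $n\epsilon_n^2\ge\log n$ and*
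$$\mu_0\big(\|p_a-p^\dagger\|_{\mathcal E}\le\epsilon_n\big)\ge e^{-n\epsilon_n^2},\tag{2.2}$$
*then the posterior is consistent at $a^\dagger$ in $L^\infty$ with rate $\epsilon_n^{\alpha/(\alpha+\kappa)}$. For white noise this rate cannot be improved under these assumptions.*

**Remark 2.** In [1] the space $\mathcal E$ is identified with $H^r$, and a small ball exponent $\rho$ gives (2.2) with $\epsilon_n\asymp n^{-1/(2+\rho)}$. Theorem 4.1 of [1] states all exponents below
$$\Big(\frac{\alpha}{\alpha+2+d/2-r}\wedge1\Big)\Big(\frac1{2+\rho}\wedge\frac{\alpha}{2(\alpha+1+d/(2r))}\Big).$$
Theorem 2.3 removes the last term, includes the endpoint, and drops the condition $\alpha>r+d/2-2$. The proof in [1] also uses a $C^{\alpha+2}$-bound on $p$, whereas $a\in C^\alpha$ only gives $C^{\alpha+1}$. Proposition 3.2 makes up for the missing derivative.

## 3. Stability Results

We fix $a^\dagger$ in one of the two classes. Implicit constants depend only on $D,f,\alpha,R$. The pair $(X,Y)$ stands for $(H^\alpha,L^2)$ or $(C^\alpha,L^\infty)$, according to the class. We also fix an integer $m>\alpha+1$.

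### 3.1. The Transport Operator and a Commutator Estimate

Put
$$b=a^\dagger\nabla p^\dagger,\qquad Tw=-\nabla\cdot(wb)=fw-b\cdot\nabla w.$$
The field $b$ is bounded in $X$ by Appendix A. Since $p^\dagger\ge0$, we have $b=-|b|\nu$ on $\partial D$. If $a=a^\dagger(1+w)$ and $v=p_a-p^\dagger$, then subtracting the two equations gives
$$Tw=\nabla\cdot(a\nabla v).\tag{3.1}$$
The derivative of $\log a\mapsto p_a$ at $\log a^\dagger$ is the operator $A$, where $Aw\in H_0^1$ solves $\nabla\cdot(a^\dagger\nabla Aw)=Tw$.

As in [2, 3], we have
$$\|w\|_Y\lesssim\|Tw\|_Y\qquad\text{for }w\in C^1(\bar D).\tag{3.2}$$
For $Y=L^2$, this follows from $2\int wTw=\int fw^2+\int_{\partial D}|b|w^2$. For $Y=L^\infty$, note that $w\,b\cdot\nabla w\le0$ at a maximum point of $|w|$, also if this point lies on $\partial D$.

**Lemma 3.1.** *Let $\phi\in C_c^\infty(\mathbb R^d)$ have integral one and vanishing moments of orders $1,\dots,m$. Put $S_tu(x)=\int\phi(z)u(x+tz)\,dz$ for $0<t\le1$. Then, on $\mathbb R^d$,*
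$$\|S_tw-w\|_Y+t\|\nabla(S_tw-w)\|_Y\lesssim t^\alpha\|w\|_X,$$
$$\|S_t(u\,\partial_iw)-u\,\partial_iS_tw\|_Y\lesssim t^\alpha\|u\|_X\|w\|_X,\tag{3.3}$$
$$\|S_t\nabla\cdot(a\nabla v)-\nabla\cdot(S_ta\,\nabla S_tv)\|_Y\lesssim t^\alpha\|a\|_X\|\nabla v\|_X.\tag{3.4}$$

*Proof.* The first bound is standard. The commutator in (3.3) equals
$$\int\phi(z)\,\big(u(x+tz)-u(x)\big)\,\partial_iw(x+tz)\,dz.$$

In the Hölder case, expand both factors in $z$. The first is $O(t)$ and has a Taylor remainder $O(t^\alpha)$. The second has a remainder $O(t^{\alpha-1})$. Their product is therefore a polynomial of degree at most $m$ without constant term, plus $O(t^\alpha)$. The polynomial integrates to zero against $\phi$.

In the Sobolev case, the Fourier transform of the commutator at $k$ is bounded by a multiple of
$$\int|\hat\phi(-tk)-\hat\phi(-tl)|\,|\hat u(k-l)|\,|l|\,|\hat w(l)|\,dl.$$
Since $|\nabla\hat\phi(k)|\lesssim|k|^{\alpha-1}$, the first factor is $\lesssim t^\alpha(|k-l|^\alpha+|k-l||l|^{\alpha-1})$. Young's inequality gives (3.3), because $\int|l||\hat w(l)|\,dl\lesssim\|w\|_{H^\alpha}$ and the same holds for $u$.

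Finally, (3.3) replaces $S_t(a\Delta v)$ by $a\Delta S_tv$, and $S_t(\nabla v\cdot\nabla a)$ by $\nabla v\cdot\nabla S_ta$. The first bound then replaces $a$ by $S_ta$ and $\nabla v$ by $\nabla S_tv$. This proves (3.4). ∎

Near the boundary we use one-sided kernels. Cover $\bar D$ by finitely many small balls $U_j'$. Let $U_j$ be the concentric balls of twice the radius, and put $D_j=D\cap U_j$. Choose kernels $\phi^j$ as in Lemma 3.1, supported in the unit ball, such that
$$x+t\operatorname{supp}\phi^j\subset D\qquad\text{for }x\in\bar D_j\text{ and }0<t\le t_0.$$
At the boundary it suffices to support $\phi^j$ in a small ball on the inner normal. After extending functions to $\mathbb R^d$, Lemma 3.1 applies on $D_j$ to the corresponding operators $S^j_t$. We write
$$[v]_t=\max_j\ \max_{1\le|\gamma|\le2}\ \sup_{D_j}|\partial^\gamma S_t^jv|.$$

### 3.2. Global Estimates

**Proposition 3.2.** *Let $t\le t_0$.*

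1. *Let $a^\dagger\in\mathcal H^\alpha(R)$ and $w\in H^\alpha$. Suppose that $Tw=\nabla\cdot(a\nabla v)$ with $v\in H^1$ and $\|a\|_{C^1}\lesssim1$. Then*
$$\|w\|+\max_j\|TS_t^jw\|_{L^2(D_j)}\lesssim t^{-2}\|v\|+t^\alpha\|w\|_{H^\alpha}.$$
2. *If $a,a^\dagger\in\mathcal C^\alpha(R)$, then $\|a-a^\dagger\|_\infty\lesssim[p_a-p^\dagger]_t+t^\alpha$.*

*Proof.* Lemma 3.1 gives
$$\|TS_t^jw-S_t^jTw\|_{Y(D_j)}\lesssim t^\alpha\|w\|_X.$$
Take a partition of unity $\chi_j$ subordinate to the $U_j'$, and put $u=\sum_j\chi_jS_t^jw$. Then $\|u-w\|_Y\lesssim t^\alpha\|w\|_X$ and
$$Tu=\sum_j\chi_jTS_t^jw-\sum_j(b\cdot\nabla\chi_j)(S_t^jw-w).$$
Applying (3.2) to $u$, we obtain
$$\|w\|_Y\lesssim\max_j\|S_t^jTw\|_{Y(D_j)}+t^\alpha\|w\|_X.$$

In case 1, write $Tw=\Delta(av)-\nabla\cdot(v\nabla a)$ and move the derivatives onto the kernel. This gives $\|S^j_tTw\|_{L^2(D_j)}\lesssim t^{-2}\|v\|$.

In case 2, take $w=a/a^\dagger-1$. Then (3.1) and (3.4) give $|S_t^jTw|\lesssim[p_a-p^\dagger]_t+t^\alpha$ on $D_j$. ∎

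Since $[v]_t\lesssim t^{-2-d/2}\|v\|$, optimising over $t$ yields
$$\|a-a^\dagger\|\lesssim\|p_a-p^\dagger\|^{\frac{\alpha}{\alpha+2}}\ \text{ on }\mathcal H^\alpha(R),\qquad \|a-a^\dagger\|_\infty\lesssim\|p_a-p^\dagger\|^{\frac{\alpha}{\alpha+2+d/2}}\ \text{ on }\mathcal C^\alpha(R).$$
The perturbations in Section 5 show that both exponents are optimal. A related $L^2$-estimate is proved by duality in [8].

### 3.3. A Pointwise Estimate

The global estimates do not show how few modes are strongly damped. The next result does. Put
$$V_t(x)=\frac{t^{1-d}}{t+|\nabla p^\dagger(x)|}.$$

**Proposition 3.3.** *If $\alpha>d+2$ and $a^\dagger\in\mathcal H^\alpha(R)$, then for small $t$, all $w\in H^\alpha$ and all $x\in D$,*
$$|w(x)|^2\lesssim V_t(x)\,q^2,\qquad q=t^{-2}\|Aw\|+t^\alpha\|w\|_{H^\alpha}.$$

*Proof.* Let $x\in U_j'$, and drop the index $j$ from $S_t^j$. We claim that, for $u\in H^1(D_j)$ and with norms taken over $D_j$,
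$$|S_tu(x)|^2\lesssim V_t(x)\,\|u\|\,(\|u\|+\|Tu\|).\tag{3.5}$$
By the Cauchy–Schwarz inequality, $|S_tu(x)|^2\lesssim t^{-d}\int_{D\cap B(x,t)}u^2$. This proves the claim if $|b(x)|\lesssim t$.

Otherwise, put $e=b(x)/|b(x)|$ and $\sigma=c|b(x)|\ge t$. We choose the constant $c$ so small that $B(x,2\sigma)\subset U_j$ and, on $D\cap B(x,2\sigma)$, both $b\cdot e\ge|b(x)|/2$ and $|b|\le2|b(x)|$. Define
$$\chi(z)=\eta\Big(\frac{z-x}{\sigma}\Big)\,\varphi\Big(\frac{e\cdot(z-x)}{t}\Big).$$
Here $\eta\ge0$ is a cut-off supported in $B(0,2)$ and equal to one on $B(0,1)$. The function $\varphi\ge0$ is smooth, bounded and nondecreasing, with $\varphi'=1$ on $[-1,1]$. Then
$$b\cdot\nabla\chi\ge\frac{|b(x)|}{2t}\mathbf 1_{B(x,t)}-C.$$
Since $\chi\ge0$ and $b\cdot\nu\le0$, the divergence theorem applied to $\chi u^2b$ gives
$$\int u^2\,b\cdot\nabla\chi\le\int\chi\,(2uTu-fu^2).$$
These two inequalities prove (3.5).

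Now let $s_k=2^{-k}t$ and $u_k=(S_{s_{k+1}}-S_{s_k})w$. Convolutions commute, so
$$w(x)=S_tS_tw(x)+\sum_{k\ge0}(S_{s_{k+1}}+S_{s_k})u_k(x).$$
Lemma 3.1 and Proposition 3.2, applied with $v=Aw$, give
$$\|S_tw\|+\|TS_tw\|\lesssim q,\qquad\|u_k\|\lesssim2^{-k\alpha}q,\qquad\|Tu_k\|\lesssim4^kq.$$
Moreover $V_{s_k}\le2^{kd}V_t$. By (3.5), the $k$-th summand is $\lesssim2^{k(d+2-\alpha)/2}V_t(x)^{1/2}q$, and these bounds are summable. ∎

**Lemma 3.4.** *On both classes, $I_t(a^\dagger)\lesssim\log(1/t)$ for $t\le1/2$.*

*Proof.* We have $\nabla\cdot b=-f$, and $\nabla b$ is uniformly Hölder continuous. After extending $b$, we can cover $\bar D$ by boundedly many cubes, on each of which $\partial_ib_i\le-\min f/(2d)$ for some $i$. Fubini's theorem in the direction $i$ shows that $\{|b|\le s\}$ has measure $O(s)$. Summing over dyadic $s\ge t$ proves the claim. ∎

## 4. Posterior Consistency for the Elliptic Inverse Problem

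### 4.1. Uniformly Bounded Priors

*Proof of Theorem 2.3.* In this proof, $\ell$ is formed with the inner product of $\mathcal E$. Restrict $\mu_0$ to the set in (2.2) and apply Jensen's inequality. This gives
$$\log\int e^\ell d\mu_0\ge-\tfrac32n\epsilon_n^2+G,$$
where $G$ is a centred Gaussian variable of variance at most $n\epsilon_n^2$. Hence $\int e^\ell d\mu_0\ge e^{-2n\epsilon_n^2}$ with probability tending to one.

For $|\gamma|\le2$, the functional $v\mapsto\partial^\gamma S_t^jv(x)$ has squared norm on $H^r$ bounded by a multiple of
$$\int(1+|k|^2)^{2-r}|\hat\phi^j(tk)|^2\,dk\lesssim t^{-2\kappa}.$$
Its gradient in $x$ has norm $O(t^{-\kappa-1})$. Choose $t=\epsilon_n^{1/(\alpha+\kappa)}$, so that $\log(1/t)\lesssim n\epsilon_n^2$. By (A.1) and (A.2), for large $M$,
$$\mathbb P\big(n^{-1/2}[\xi]_t>Mt^{-\kappa}\epsilon_n\big)\le e^{-3n\epsilon_n^2}.$$
Apply the testing principle of Appendix A with the event $\{[y-p^\dagger]_t\le Mt^{-\kappa}\epsilon_n\}$. It shows that the posterior concentrates on
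$$[p_a-p^\dagger]_t\le2Mt^{-\kappa}\epsilon_n=2Mt^\alpha.$$
Proposition 3.2 now gives the rate. Its optimality is shown in Section 5.3. ∎

### 4.2. Priors Defined through the Pressure

We take a Gaussian prior for $p$ and pull it back to $a$. Its covariance is chosen so that the posterior mean acts as a convolution away from $\partial D$. This makes (3.4) available for the bias.

#### 4.2.1. The Coefficient Belonging to a Pressure

Let $\mathcal P$ consist of all $p\in C^3(\bar D)$ such that, for some $C,c>0$,
$$p=0\ \text{ and }\ \partial_\nu p\le-c\ \text{ on }\partial D,\qquad\Delta p\le C|\nabla p|^2-c\ \text{ in }D.\tag{4.1}$$
For $p\in\mathcal P$, the flow $\dot X_s=\nabla p(X_s)$ maps $\bar D$ into itself for $s\ge0$. Its Jacobian is
$$J_s=\exp\int_0^s\Delta p(X_u)\,du.$$
Since $\int_0^s|\nabla p(X_u)|^2du\le\operatorname{osc}p$, we have $J_s\le e^{C\operatorname{osc}p-cs}$. A change of variables then gives
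$$\|g(X_s)J_s\|_Y\le e^{C\operatorname{osc}p-cs/2}\|g\|_Y,\qquad Y\in\{L^2,L^\infty\}.\tag{4.2}$$

For $\lambda\ge0$ define
$$\mathsf G^\lambda_pg=\int_0^\infty e^{-\lambda s}g(X_s)J_s\,ds,\qquad\mathsf G_p=\mathsf G^0_p,\qquad a_p=\mathsf G_pf.$$
Differentiating $h(X_s)J_s$ in $s$ shows that
$$\mathsf G_p\big(-\nabla\cdot(h\nabla p)\big)=h\qquad\text{for }h\in C^1(\bar D).\tag{4.3}$$

The function $a_p$ is continuous and positive, and $\partial_s(a_p(X_s)J_s)=-f(X_s)J_s$. For $\psi\in C_c^\infty(D)$, differentiate the identity $\int a_p(X_s)J_s\psi=\int a_p\,\psi(X_{-s})$ at $s=0$. This gives $\int f\psi=\int a_p\nabla p\cdot\nabla\psi$. Thus $p$ is the pressure of $a_p$.

#### 4.2.2. A Symmetric Smoother

Fix $\eta\in C_c^\infty(B(0,1))$ with $\eta\ge0$ and $\eta>0$ on $\bar B(0,1/2)$. Fix also a smooth defining function $\varrho$ of $D$, so that $\varrho\asymp\operatorname{dist}(\cdot,\partial D)$. For $z\in D$ put
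$$\omega_z(x)=\frac{\eta((x-z)/t)}{\int_D\eta((x-z')/t)\,dz'}.$$
If $\operatorname{dist}(z,\partial D)>t$, let $\mathcal V_z$ be the space of polynomials of degree at most $m$. Otherwise let $\mathcal V_z$ be $\varrho$ times this space. Let $\pi_z$ be the orthogonal projection onto $\mathcal V_z$ in $L^2(D,\omega_z\,dx)$, and define
$$\mathsf Mu=\int_D\omega_z\,\pi_zu\,dz.$$

**Lemma 4.1.** *For small $t$ the following statements hold.*

1. *$\mathsf M$ is symmetric on $L^2(D)$, and $0\le\mathsf M\le1$. Its kernel is smooth, with derivatives of order $k$ of size $O(t^{-d-k})$. The kernel vanishes if $|x-x'|\ge2t$ or $x\in\partial D$.*
2. *On $D^t=\{x\in D:\operatorname{dist}(x,\partial D)>3t\}$ we have $\mathsf M=S_t$ for a fixed kernel $\phi$ as in Lemma 3.1.*
3. *If $u=0$ on $\partial D$, then*
$$\|\mathsf Mu-u\|_{C^k}\lesssim t^{\alpha+1-k}\|u\|_{C^{\alpha+1}}\quad(k\le2),$$
$$\|\mathsf Mu-u\|_{H^2}\lesssim t^{\alpha-1}\|u\|_{H^{\alpha+1}},\qquad\|\mathsf Mu\|_{C^3}\lesssim t^{-2}\|u\|_{C^1}.$$

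*Proof.* We have $\int_D\omega_z\,dz=1$ and
$$\langle\mathsf Mu,u'\rangle=\int_D\langle\pi_zu,\pi_zu'\rangle_{L^2(\omega_z)}\,dz.$$
This gives symmetry and $0\le\mathsf M\le1$.

The derivatives of $\omega_z$ of order $k$ are $O(t^{-d-k})$. The set $D\cap B(z,t/2)$ contains a ball of radius $ct$ on which $\omega_z\gtrsim t^{-d}$ and $\varrho\gtrsim t$. By equivalence of norms on polynomials, an orthonormal basis $(q_{z,i})$ of $\mathcal V_z$ therefore has derivatives of order $k$ of size $O(t^{-k})$ on $D\cap B(z,t)$. The kernel of $\mathsf M$ is
$$\int_D\omega_z(x)\,\omega_z(x')\sum_iq_{z,i}(x)\,q_{z,i}(x')\,dz,$$
and part 1 follows. On $D^t$ the construction commutes with translations and scaling, and it reproduces polynomials of degree $m$. This is part 2.

For any choice of $q_z\in\mathcal V_z$,
$$\mathsf Mu-u=\int_D\omega_z\,(\pi_z-1)(u-q_z)\,dz.$$
In the Hölder case it thus suffices to find $q_z$ with $|\nabla^k(u-q_z)|\lesssim t^{\alpha+1-k}\|u\|_{C^{\alpha+1}}$ on $D\cap B(z,t)$ for $k\le2$. For interior $z$ we use the Taylor polynomial. Otherwise we expand $u$ at a nearest boundary point, in coordinates of which $\varrho$ is the last. The resulting polynomial is $\varrho$ times a smooth function, and we replace that function by its Taylor polynomial of degree $m$ in $x$.

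In the Sobolev case, let $3\le k\le m+1$ be an integer. Hardy's inequality gives $\|u/\varrho\|_{H^{k-1}}\lesssim\|u\|_{H^k}$. Apply the Bramble–Hilbert lemma on $B(z,t)$ to an extension of $u$ or of $u/\varrho$, respectively, and integrate over $z$. This gives $\|\mathsf Mu-u\|_{H^2}\lesssim t^{k-2}\|u\|_{H^k}$. Since $\alpha+1>3$, the claim follows by interpolation.

The last bound follows from part 2 on $D^t$. Elsewhere it follows from part 1, because $|u|\lesssim t\|u\|_{C^1}$ on the support of the kernel. ∎

#### 4.2.3. The Prior and its Posterior

Put $\mathsf M_n=(1-1/n)\mathsf M$ and
$$\tilde\mu_0=\mathcal N\big(0,\ n^{-1}\mathsf M_n(1-\mathsf M_n)^{-1}\big).$$
This covariance is dominated by $\mathsf M$, so draws are smooth and vanish on $\partial D$. **The prior $\mu_0$ is the law of $a_p$, where $p\sim\tilde\mu_0$ is conditioned on $\mathcal P$.** The proof below shows in particular that $\tilde\mu_0(\mathcal P)>0$ for large $n$.

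*Proof of Theorem 2.1, parts 1 and 2.* The posterior for the prior $\tilde\mu_0$ is $\mathcal N(\mathsf M_ny,n^{-1}\mathsf M_n)$. The measure $\mu^y$ is obtained from it by conditioning on $\mathcal P$ and applying $p\mapsto a_p$. We may therefore work with the joint law of the data and a draw $p$ from this Gaussian posterior. It suffices to show that, with probability tending to one, $p\in\mathcal P$ and $a_p$ is close to $a^\dagger$.

Under the joint law,
$$p=\bar p+\zeta,\qquad\bar p=\mathsf M_np^\dagger,\qquad\zeta\sim\mathcal N\big(0,n^{-1}(\mathsf M_n+\mathsf M_n^2)\big).$$
By Lemma 4.1, (A.1) and (A.2), with probability tending to one,
$$\|\zeta\|_{C^k}\lesssim t^{-k}\delta\quad(k\le3),\qquad\delta^2=n^{-1}t^{-d}\log n.\tag{4.4}$$
For both choices of $t$ we have $t^{-2}\delta\to0$.

In both classes, $p^\dagger$ is bounded in $C^{2+\gamma}$ for some $\gamma>0$. Hence $\bar p$ and $p$ tend to $p^\dagger$ in $C^2$, and $\|\nabla\bar p-\nabla p^\dagger\|_\infty\lesssim t$. The function $p^\dagger$ satisfies (4.1) with uniform constants, by Hopf's lemma and the identity
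$$\Delta p^\dagger=-f/a^\dagger-\nabla\log a^\dagger\cdot\nabla p^\dagger.$$
So $p$ and $\bar p$ belong to $\mathcal P$, also with uniform constants.

Let $\bar a$ be $S_t$ applied to an extension of $a^\dagger$, with the kernel of Lemma 4.1. Then $\|\bar a-a^\dagger\|_Y\lesssim t^\alpha$, $\|\bar a\|_{C^1}\lesssim1$ and $\|\bar a\|_{C^2}\lesssim t^{-1}$. By (4.3),
$$a_p-\bar a=\mathsf G_pg_0+\mathsf G_pg_1,\qquad g_0=f+\nabla\cdot(\bar a\nabla\bar p),\qquad g_1=\nabla\cdot(\bar a\nabla\zeta).$$

*The bias.* Inequality (3.4) gives $\|g_0\|_{Y(D^t)}\lesssim t^\alpha$. On the whole domain, Lemmas 3.1 and 4.1 give $\|g_0\|_Y\lesssim t^{\alpha-1}$. In a fixed collar of $\partial D$ we have $\nabla p\cdot\nabla\operatorname{dist}(\cdot,\partial D)\ge c$. Consequently every trajectory lies in $D^t$ for all $s\ge Ct$. By (4.2),
$$\|\mathsf G_pg_0\|_Y\lesssim t^\alpha+t\cdot t^{\alpha-1}\lesssim t^\alpha.$$

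*The noise in $L^\infty$.* By (4.2) and (4.4), $\|\mathsf G_pg_1\|_\infty\lesssim t^{-2}\delta$. This equals $t^\alpha$ for the choice of $t$ in part 2, which is thereby proved.

*The noise in $L^2$.* The resolvent identity $\mathsf G_p=(1+\lambda\mathsf G_p)\mathsf G_p^\lambda$ reduces the problem to bounding $\|\mathsf G_p^\lambda g_1\|$, for a large fixed $\lambda$.

We first remove the dependence of the flow on $\zeta$. Let $\bar X$ and $\bar J$ belong to $\bar p$. Gronwall's inequality, (4.4) and the bound $\|\bar p\|_{C^3}\lesssim t^{-2}$ give
$$|X_s-\bar X_s|\lesssim e^{Cs}t^{-1}\delta,\qquad|J_s-\bar J_s|\lesssim e^{Cs}t^{-3}\delta.$$
Also $\|g_1\|_{C^k}\lesssim t^{-2-k}\delta$ for $k=0,1$. For $\lambda>C+1$ it follows that
$$\|\mathsf G_p^\lambda g_1-\mathsf G^\lambda_{\bar p}g_1\|_\infty\lesssim t^{-5}\delta^2\le t^{2\alpha-2}\log n=o(t^\alpha),$$
where we used (2.1) and $\alpha>2$.

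The field $W=\mathsf G^\lambda_{\bar p}g_1$ is centred Gaussian. By Lemma 4.1,
$$|\operatorname{Cov}(g_1(x),g_1(x'))|\lesssim n^{-1}t^{-4-d}\,\mathbf 1\{|x-x'|\le4t\}.\tag{4.5}$$
Therefore
$$\operatorname{Var}W(x)\lesssim n^{-1}t^{-4-d}\int_0^\infty\!\!\int_0^\infty e^{-\lambda(2s+u)}\,\mathbf 1\{|\bar X_{s+u}(x)-\bar X_s(x)|\le4t\}\,du\,ds.$$

Along the flow, $|\nabla\bar p(\bar X_u(z))|\ge e^{-Cu}|\nabla\bar p(z)|$. If $|\bar X_u(z)-z|\le4t$, we thus have
$$\min(u,1)\,|\nabla\bar p(z)|^2\lesssim\bar p(\bar X_u(z))-\bar p(z)\lesssim t\,(|\nabla\bar p(z)|+t).$$
When $|\nabla\bar p(z)|/t$ is large, this forces $u\lesssim t/|\nabla\bar p(z)|$. Taking $z=\bar X_s(x)$, we see that the integral over $u$ is bounded by a multiple of
$$\frac{e^{-2\lambda s}\,t}{t+|\nabla\bar p(\bar X_s(x))|}\lesssim\frac{e^{(C-2\lambda)s}\,t}{t+|\nabla p^\dagger(x)|}.$$
Integrating over $s$ and $x$ gives
$$\mathbb E\|W\|^2\lesssim n^{-1}t^{-3-d}I_t(a^\dagger).$$
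By (4.2), (4.5) and Schur's test, the covariance operator of $W$ has norm $O(n^{-1}t^{-4})=o(t^{2\alpha})$. Hence (A.1) gives $\|W\|\lesssim r_n(a^\dagger)$ with probability tending to one. This proves part 1. ∎

### 4.3. Log-Gaussian Priors

For the priors of Theorem 2.2 the posterior is not explicit, and we compare it with the Gaussian posterior of the linearised problem. Proposition 3.3 bounds the variance of the latter and shows that deviations beyond $Mr_n$ have probability at most $e^{-3/\tau^2}$. On a set carrying most of both posteriors, the two log-likelihoods differ by at most $\tau^{-2}$. The details are given in Appendix B.

## 5. Optimality of the Rates

### 5.1. Perturbations which are Hard to Detect

**Lemma 5.1.** *Let $a_0\in C^1(\bar D)$ be positive, with smooth pressure $p_0$. Let $h=\partial_e^2\Psi$, where $e$ is a unit vector and $\Psi\in C_c^\infty(D)$. If $\|h\|_{C^1}\le\frac12\min a_0$, then*
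$$\|p_{a_0+h}-p_0\|\lesssim\|\nabla p_0\cdot\nabla\Psi\|+\|\Psi\|,$$
*with a constant depending on $a_0$.*

*Proof.* Put $G=\nabla p_0$ and $v=p_{a_0+h}-p_0$. Let $u\in H^2\cap H_0^1$ solve $\nabla\cdot((a_0+h)\nabla u)=v$, so that $\|u\|_{H^2}\lesssim\|v\|$. Then $\|v\|^2=-\langle\nabla\cdot(hG),u\rangle$. Insert
$$hG=\partial_e^2(\Psi G)-2\partial_e(\Psi\,\partial_eG)+\Psi\,\partial_e^2G$$
and move two derivatives onto $u$. This gives $\|v\|^2\lesssim(\|\nabla\cdot(\Psi G)\|+\|\Psi\|)\|u\|_{H^2}$. ∎

A similar duality argument is used in [10] for a bump at a critical point. The logarithms come from pressures with a whole ridge of critical points. Such pressures exist for every domain and every source.

**Lemma 5.2.** *For every $k\ge1$ there is a positive $a_0\in C^k(\bar D)$ whose pressure $p_0$ is smooth and, after a translation, equals $\mathrm{const}-x_1^2$ near $0\in D$.*

*Proof.* Let $\lambda_+(Q)$ be the positive part of the largest eigenvalue of a symmetric matrix $Q$. The function $\mathcal F(Q)=\operatorname{tr}Q+k\lambda_+(Q)$ is convex and monotone.

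On a thin collar of $\partial D$, put $q_1=C_1(1-e^{-\beta\operatorname{dist}(x,\partial D)})$. For large $\beta$ we have $\mathcal F(\nabla^2q_1)<0$ there. Choose the origin outside the collar and put $q_2=C_2-x_1^2$, with $q_2\ge2$ on $\bar D$. Then $\mathcal F(\nabla^2q_2)=-2$. Take $C_1$ so large that $q_1\ge q_2+1$ on the inner half of the collar.

Let $\varphi$ be smooth and convex with $\varphi(s)=|s|$ for $|s|\ge1$. Define
$$p_0=\tfrac12\big(q_1+q_2-\varphi(q_1-q_2)\big)$$
on the collar, and $p_0=q_2$ elsewhere. This function is smooth and equals $q_1$ near $\partial D$. On the collar, its Hessian is at most a convex combination of $\nabla^2q_1$ and $\nabla^2q_2$. Hence $\mathcal F(\nabla^2p_0)\le-c$ on $\bar D$, and $p_0\in\mathcal P$.

Put $a_0=\mathsf G_{p_0}f$ and $\Lambda(s)=\int_0^s\lambda_+(\nabla^2p_0(X_u))\,du$. The linearised flow from time $u$ to time $s$ has norm at most $e^{\Lambda(s)-\Lambda(u)}$. Induction with Duhamel's formula gives
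$$|\nabla^jX_s|\lesssim(1+s)^Ce^{j\Lambda(s)}\qquad(1\le j\le k).$$
The derivatives of $f(X_s)J_s$ up to order $k$ are therefore bounded by a multiple of
$$(1+s)^Ce^{k\Lambda(s)}J_s\le(1+s)^Ce^{-cs}.$$
Differentiating under the integral shows that $a_0\in C^k(\bar D)$. ∎

### 5.2. The Lower Bounds

*Proof of Theorem 2.1, parts 3 and 4.* We apply Fano's inequality from Appendix A to coefficients $a_0+\partial_e^2\Psi$. Their Kullback–Leibler divergence from $a_0$ is $\frac n2\|p_a-p_0\|^2$, which we bound by Lemma 5.1. Below, $c$ is a small constant, and $\varphi,\Phi$ are fixed nonzero bump functions.

*Part 4.* Let $a_0=1$ and $nt^{2\alpha+3+d}=1$. Since $\Delta p_0\neq0$, every ball in $D$ contains a smaller ball on which $\nabla p_0\ne0$. After shrinking it, we have coordinates $(z_1,z')$ on this ball with $\nabla p_0\cdot\nabla=\partial_{z_1}$, and a unit vector $e$ with $\partial_ez_2$ bounded below by a positive constant.

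Take $N\asymp t^{1-d}$ functions
$$\Psi_j=\varphi(z_1)\,\Phi(z'/t-j)$$
with disjoint supports in the ball. They satisfy $\|\Psi_j\|^2\asymp t^{d-1}$ and $\|\nabla p_0\cdot\nabla\Psi_j\|\lesssim\|\Psi_j\|$. On each line in the direction $e$, the support of $\Psi_j$ lies in an interval of length $O(t)$. Poincaré's inequality thus gives $\|\partial_e^2\Psi_j\|\gtrsim t^{-2}\|\Psi_j\|$.

For $\omega\in\{0,1\}^N$ put $\Psi=ct^{\alpha+2}\sum_j\omega_j\Psi_j$. Then $\|\partial_e^2\Psi\|_{C^k}\lesssim ct^{\alpha-k}$ for every integer $k$. By interpolation, the coefficients lie in both classes if $c$ is small. Their divergences are $\lesssim c^2nt^{2\alpha+4}\asymp c^2N$. The Varshamov–Gilbert bound provides $2^{N/8}$ of them with mutual $L^2$-distances $\gtrsim ct^\alpha$. Fano's inequality gives the lower rate $t^\alpha$.

*Part 3 in $L^2$.* Take $a_0$ from Lemma 5.2 with $k>\alpha+1$, and let $R_0$ exceed the norm of $\log a_0$ by one. Near the origin, $\nabla p_0\cdot\nabla=-2x_1\partial_1$. Let $e=e_2$, $nt^{2\alpha+3+d}=\log n$ and $\operatorname{supp}\varphi\subset(1,2)$. For a large fixed $l_0$, consider
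$$\Psi_{l,j}=2^{l/2}\varphi(2^lx_1)\,\Phi(x'/t-j),\qquad l_0\le l\le\log_2(1/t).$$
We obtain $N\asymp t^{1-d}\log n$ functions with disjoint supports near the origin. They satisfy
$$\|\Psi_{l,j}\|^2\asymp\|x_1\partial_1\Psi_{l,j}\|^2\asymp t^{d-1},\qquad\|\partial_2^2\Psi_{l,j}\|\asymp t^{-2}\|\Psi_{l,j}\|.$$
Put $\Psi=ct^{\alpha+2}(\log n)^{-1/2}\sum\omega_{l,j}\Psi_{l,j}$. Then $\|\partial_2^2\Psi\|_{H^i}\lesssim ct^{\alpha-i}$ for every integer $i$, so the coefficients lie in $\mathcal H^\alpha(R_0)$. The divergences are again $\lesssim c^2N$, and the Varshamov–Gilbert bound again gives distances $\gtrsim ct^\alpha$.

*Part 3 in $L^\infty$.* With the same $a_0$, let $nt^{2\alpha+4+d}=\log n$. Use the $N\asymp t^{1-d}$ single bumps
$$\Psi=ct^{\alpha+2}\,\Phi\big(x/t-(0,j)\big),$$
placed along the ridge with disjoint supports. The coefficients lie in $\mathcal C^\alpha(R_0)$ and have mutual $L^\infty$-distances $\gtrsim ct^\alpha$. Their divergences are $\lesssim c^2nt^{2\alpha+4+d}\asymp c^2\log N$. ∎

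### 5.3. Optimality in Theorem 2.3

Let the noise be white, let $a^\dagger=1$, and fix $\rho>0$. Place single bumps as above at a maximum point of $p^\dagger$. Since $|\nabla p^\dagger|\lesssim t$ on their support, Lemma 5.1 gives coefficients $a_k\in\mathcal C^\alpha(R)$, for all large $k$, with
$$\|p_{a_k}-p^\dagger\|\le2^{-k},\qquad\|a_k-1\|_\infty\asymp2^{-k\alpha/(\alpha+2+d/2)}.$$
Give $a_k$ prior mass proportional to $\exp(-2^{k\rho})$. Then (2.2) holds with $\epsilon_n=Cn^{-1/(2+\rho)}$.

For small $c$, the set $\{a_k:2^{-k}\le c\epsilon_n\}$ has prior mass at most $e^{-3n\epsilon_n^2}$. Its posterior mass tends to zero by the testing principle and the first step of Section 4.1. The posterior therefore stays at a distance $\gtrsim\epsilon_n^{\alpha/(\alpha+2+d/2)}$ from the truth. ∎

## 6. Concluding Remarks

The minimax rates for (1.1) are governed by perturbations that follow the streamlines, and Bayesian procedures attain them. Three limitations remain. For priors placed directly on $\log a$, we have proved optimality only in $L^2$ and only for $\alpha>d+4$, a threshold which we do not expect to be sharp. The optimal priors are tuned to $\alpha$, so adaptation as in [8] is left open. Finally, we have treated the small noise limit only, and not pointwise observations.

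## Appendix A. Review of Technical Tools

**Elliptic estimates** [17, 18]. The pressure is bounded in $C^{\alpha+1}$ on $\mathcal C^\alpha(R)$ and in $H^{\alpha+1}$ on $\mathcal H^\alpha(R)$. On the latter class, the Dirichlet solution operator of $\nabla\cdot(a\nabla u)=g$ is uniformly bounded from $H^{\sigma-1}$ to $H^{\sigma+1}$ for $1\le\sigma\le\alpha$. For $\sigma=1$, only a $C^1$-bound on $\log a$ is needed. The other cases follow by bootstrapping in $\Delta u=g/a-\nabla\log a\cdot\nabla u$.

**Gaussian estimates** [16, Chapter 2]. Let $Z$ be centred Gaussian, and let $|\cdot|$ be a seminorm given by a supremum of linear functionals. If these have variance at most $\sigma^2$ (the *weak variance*), then
$$\mathbb P(|Z|>\mathbb E|Z|+\sigma u)\le e^{-u^2/2}.\tag{A.1}$$
If a centred Gaussian field on a bounded subset of $\mathbb R^d$ satisfies $\operatorname{Var}Z(x)\le\sigma^2$ and $\operatorname{Var}(Z(x)-Z(x'))\le\sigma^2|x-x'|^2/t^2$, with $t\le1/2$, then
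$$\mathbb E\sup|Z|\lesssim\sigma\sqrt{\log(1/t)}.\tag{A.2}$$

**Testing principle.** Suppose that, with probability tending to one under $a^\dagger$, an event $\Omega$ occurs and $\int e^\ell d\mu_0\ge e^{-\Gamma_n}$. If
$$\int_E\mathbb P_a(\Omega)\,d\mu_0(a)=o(e^{-\Gamma_n}),$$
then $\mathbb E\mu^y(E)\to0$. Indeed, by Fubini's theorem the integral equals $\mathbb E[\mathbf 1_\Omega\int_Ee^\ell d\mu_0]$.

**Fano's inequality** [19, Theorem 2.5 and Lemma 2.9]. Let $a_0,\dots,a_N$, with $N\to\infty$, have mutual distances at least $2r_n$. If their divergences from $a_0$ are at most $\frac1{10}\log N$, then $r_n$ is a lower rate. The Varshamov–Gilbert bound states that, for $N\ge8$, the cube $\{0,1\}^N$ contains zero and at least $2^{N/8}$ further points, with mutual Hamming distances at least $N/8$.

## Appendix B. Proof of Theorem 2.2

Constants may now also depend on the law of $\theta'$. Write $\theta=\log a$, $h=\theta-\theta^\dagger$ and $v=p_a-p^\dagger$.

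### B.1. Scales and Norms

Put
$$K=1/t,\qquad L=K^{\frac{\alpha+2}{\alpha+1}},\qquad\epsilon^2=L^d/n,\qquad N=\tau L^{d/2},\qquad\gamma=\frac12+\frac d{2\alpha+2}.$$
For large $n$, (2.1) gives
$$\epsilon=NL^{-\alpha-1}=NK^{-\alpha-2},\qquad n\epsilon^2=N^2\tau^{-2},\qquad\tau^{-2}\ge K,\qquad1\le N\le K^\gamma.$$
Since $d\ge2$ and $\alpha>d+4$, we have $\gamma<1$ and $3\gamma<1+d/2$. We can therefore fix $s\in(d/2,d/2+1)$ with $3\gamma<\alpha-3-s$, and $\beta\in(4+d/2,\alpha-d/2)$.

Take an orthonormal basis of $L^2(D)$ which is orthogonal in $H^m(D)$, ordered by increasing $H^m$-norm. By Weyl's law and interpolation, the coefficients $u_k$ of a function $u$ satisfy
$$\|u\|_{H^\sigma}^2\asymp\sum_kk^{2\sigma/d}u_k^2\qquad(-1\le\sigma\le m).$$
Here $H^{-1}$ means the dual of $H^1(D)$. Define
$$|u|^2=\sum_kk^{2\alpha/d}\min(1,L^d/k)^{2(\alpha-\beta)/d}u_k^2,\qquad\|u\|_\pm^2=\sum_k\max(1,k/L^d)^{\pm2s/d}u_k^2.$$
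Then $\|u\|_{H^\beta}\lesssim|u|\lesssim\|u\|_{H^\alpha}$. The norms $\|\cdot\|_\pm$ are dual to each other, and $\|u\|_+\lesssim\|u\|+L^{-s}\|u\|_{H^s}$.

Under the prior, $\operatorname{Var}\theta_k\lesssim\tau^2k^{-2\alpha/d}$. Hence $\mathbb E|\theta|^2\lesssim N^2$, and the weak variance is $O(\tau^2)$. Similarly $\mathbb E\|\xi\|_-^2\lesssim L^d$, with weak variance at most one. By (A.1), for all $M\ge M_0$,
$$\mu_0(|h|>MN)+\mathbb P(\|\xi\|_->M\sqrt n\,\epsilon)\le e^{-cM^2L^d}.\tag{B.1}$$
Let $\Omega=\{\|y-p^\dagger\|_-\le M_0\epsilon\}$. Its probability tends to one.

### B.2. Linearisation

Elliptic regularity and duality give
$$\|Ah\|_{H^{\alpha+1}}\lesssim\|h\|_{H^\alpha},\qquad\|Ah\|\lesssim\|h\|_{H^{-1}}.$$
Split $h=h_1+h_2$, where $h_1$ contains the coefficients with $k\le L^d$. Then
$$\|h_1\|_{H^\alpha}\lesssim|h|,\qquad\|h_2\|_{H^\sigma}\lesssim L^{\sigma-\alpha}|h|\quad(-1\le\sigma\le\beta).$$
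Thus $\|Ah_2\|\lesssim L^{-\alpha-1}|h|$, and the part of $Ah_1$ with $k>L^d$ obeys the same bound. It follows that
$$\|Ah\|\le\|Ah\|_-+CL^{-\alpha-1}|h|.\tag{B.2}$$
Apply Proposition 3.2 to $h_1$, interpolate with its $H^\alpha$-bound, and add $h_2$. Since $K\le L\le K^2$, we obtain
$$K^{-2}\|h\|+L^{-s-2}\|h\|_{H^s}\lesssim\|Ah\|+L^{-\alpha-1}|h|.\tag{B.3}$$

Let $\mathcal R=v-Ah$ and $w=e^h-1$. By (3.1),
$$\nabla\cdot(a^\dagger\nabla v)=-\nabla\cdot(wb+a^\dagger w\nabla v),\qquad\nabla\cdot(a^\dagger\nabla\mathcal R)=-\nabla\cdot\big((w-h)b+a^\dagger w\nabla v\big).$$
If $\|h\|_\infty\le1$, energy estimates give $\|\nabla v\|\lesssim\|h\|$ and then
$$\|\mathcal R\|\lesssim\|h\|_\infty\|h\|.\tag{B.4}$$
If $\|h\|_{H^s}$ is small, the algebra property of $H^s$ gives $\|v\|_{H^{s+1}}\lesssim\|h\|_{H^s}$ and then $\|\mathcal R\|_{H^{s+1}}\lesssim\|h\|_{H^s}^2$.

Define
$$\Theta(M)=\{|h|\le MN,\ \|Ah\|\le M\epsilon\},\qquad\ell_0(h)=-\frac n2\|Ah\|^2+\sqrt n\langle\xi,Ah\rangle.$$
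On $\Theta(M)$, (B.3) gives $\|h\|_{H^s}\lesssim\epsilon L^{s+2}\to0$, and hence $\|\mathcal R\|_+\lesssim\epsilon^2L^{s+4}=o(\epsilon)$. On $\Omega$ and $\Theta(M)$ we therefore have
$$|\ell-\ell_0|\lesssim n\epsilon\|\mathcal R\|_+\lesssim\tau^{-2}N^3L^{s+3-\alpha}\le\tau^{-2}K^{3\gamma+s+3-\alpha}.$$
The last exponent is negative. So, for every fixed $M$ and all large $n$,
$$|\ell-\ell_0|\le\tau^{-2}\qquad\text{on }\Omega\text{ and }\Theta(M).\tag{B.5}$$

### B.3. The Linearised Posterior

Let $\mu_{\rm lin}\propto e^{\ell_0}\mu_0$, viewed as a law for $h$. It is Gaussian. Its covariance $\Sigma$ has the Cameron–Martin norm
$$\|u\|_\Sigma^2=n\|Au\|^2+\tau^{-2}\|u\|_{\mathbb H}^2=nt^4\big(t^{-4}\|Au\|^2+t^{2\alpha}\|u\|^2_{\mathbb H}\big).$$
Its mean is $h_0+\sqrt n\,\Sigma A^*\xi$, where $h_0$ is defined by $\langle h_0,u\rangle_\Sigma=-\tau^{-2}\langle\theta^\dagger,u\rangle_{\mathbb H}$. In particular $\|h_0\|_\Sigma\le R/\tau$. The averaged measure $\mathbb E\mu_{\rm lin}$ is Gaussian, with mean $h_0$ and covariance $\Sigma+n\Sigma A^*A\Sigma\le2\Sigma$.

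Propositions 3.2 and 3.3 give
$$\|u\|^2\lesssim\tau^2t^{2\alpha}\|u\|_\Sigma^2,\qquad|u(x)|^2\lesssim n^{-1}t^{-4}V_t(x)\|u\|_\Sigma^2.$$
The first inequality bounds $\|h_0\|$ by $O(t^\alpha)$, and the weak variance in $L^2$ by $O(\tau^2t^{2\alpha})$. The second bounds the pointwise variance, whose integral is thus $O(n^{-1}t^{-3-d}I_t(a^\dagger))$. By (A.1), for large $M$,
$$\mathbb E\mu_{\rm lin}\big(\|h\|>Mr_n(a^\dagger)\big)\le e^{-3/\tau^2}.\tag{B.6}$$

Let $\lambda_k$ be the eigenvalues of the prior covariance of $\sqrt nA\theta$. As $A$ maps $\mathbb H$ boundedly into $H^{\alpha+1}$, we have $\lambda_k\lesssim(L^d/k)^{2(\alpha+1)/d}$. Consequently
$$\sum_k\frac{\lambda_k}{1+\lambda_k}\le\sum_k\log(1+\lambda_k)\lesssim L^d.$$
Under $\mathbb E\mu_{\rm lin}$, the second moment of $\|Ah\|$ is therefore $O(\epsilon^2)$. That of $|h|$ is $O(N^2)$, because $\Sigma$ is dominated by the prior covariance and $|h_0|\lesssim1$. The weak variances are $O(1/n)$ and $O(\tau^2)$, respectively. By (A.1) there is an $M_1$ such that $\mu_{\rm lin}(\Theta(M_1))\ge1/2$ with probability tending to one.

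The Cameron–Martin formula and the symmetry $h\mapsto-h$ of the centred measure give
$$\int e^{\ell_0}d\mu_0\ge e^{-R^2/(2\tau^2)}\prod_k(1+\lambda_k)^{-1/2}.$$
Together with (B.5), this shows that $\int e^\ell d\mu_0\ge e^{-CL^d}$ with probability tending to one. By (B.1) and the testing principle, there is an $M_2$ such that the true posterior concentrates on
$$\{|h|\le M_2N,\ \|v\|_-\le M_2\epsilon\}.\tag{B.7}$$

### B.4. Localisation

We show that, for large $n$, the set (B.7) lies in $\Theta(M_3)$ for some $M_3\ge M_1$. On this set,
$$\|h\|_{C^4}+\|\theta\|_{H^{s+2}}\lesssim N=o(K).$$
Subtract the equations $\Delta p_a+\nabla\theta\cdot\nabla p_a=-fe^{-\theta}$ for $\theta$ and $\theta^\dagger$. This gives
$$F:=-\nabla p^\dagger\cdot\nabla h+\frac f{a^\dagger}(1-e^{-h})=\Delta v+\nabla\theta\cdot\nabla v.$$

Let $x\in\bar D\cap U_j'$ be a maximum point of $|h|$, and put $\psi=t^{-d}\phi^j((\cdot-x)/t)\in C_c^\infty(D)$. Then
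$$S_t^jF(x)=\langle v,\Delta\psi-\nabla\cdot(\psi\nabla\theta)\rangle.$$
By the algebra property of $H^{s+1}$ and $K\le L$, the test function has $\|\cdot\|_+$-norm $O(K^{2+d/2}+NK^{1+d/2})$. Hence
$$|S_t^jF(x)|\lesssim\epsilon K^{2+d/2}\le NK^{-3}.$$
As in the proof of (3.2), neither summand of $F(x)$ has the sign opposite to that of $h(x)$. Therefore
$$|1-e^{-h(x)}|\lesssim NK^{-3}+|S_t^jF(x)-F(x)|.\tag{B.8}$$

We use (B.8) twice. First, since $tN\to0$, the mean value theorem bounds the last term by $CtN(1+e^{-h(x)})$. Thus $\tanh(h(x)/2)\to0$, and $\|h\|_\infty\le1$ for large $n$. Given this, the standard composition estimate yields $\|e^{-h}\|_{C^3}\lesssim1+\|h\|_{C^3}$, so that $\|F\|_{C^3}\lesssim N$. The last term of (B.8) is then $O(t^3N)$, and
$$\|h\|_\infty\lesssim NK^{-3}=o(K^{-2}).$$

Now (B.3) and (B.4) give $\|\mathcal R\|=o(1)(\|Ah\|+\epsilon)$. By (B.2),
$$\|Ah\|\le\|v\|_-+\|\mathcal R\|+C\epsilon\le o(1)\|Ah\|+C'\epsilon.$$
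This proves the inclusion.

### B.5. Conclusion

Let $E=\{\|h\|>Mr_n(a^\dagger)\}$ and $\Theta=\Theta(M_3)$. We have shown that $\mathbb E\mu^y(\Theta^c)\to0$. With probability tending to one, (B.5) gives
$$\mu^y(E\cap\Theta)\le e^{2/\tau^2}\,\frac{\mu_{\rm lin}(E)}{\mu_{\rm lin}(\Theta)}\le2e^{2/\tau^2}\mu_{\rm lin}(E).$$
By (B.6), the right-hand side has expectation at most $2e^{-1/\tau^2}\to0$. On $\Theta$ we have $\|h\|_\infty\le1$, and hence $\|a-a^\dagger\|\lesssim\|h\|$. All bounds are uniform over $\|\theta^\dagger\|_{\mathbb H}\le R$. ∎

## References

[1] S. J. Vollmer. Posterior consistency for Bayesian inverse problems through stability and regression results. *Inverse Problems* 29:125011, 2013.

[2] G. R. Richter. An inverse problem for the steady state diffusion equation. *SIAM J. Appl. Math.* 41:210–221, 1981.

[3] R. Nickl, S. van de Geer and S. Wang. Convergence rates for penalized least squares estimators in PDE constrained regression problems. *SIAM/ASA J. Uncertain. Quantif.* 8:374–413, 2020.

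[4] M. Giordano and R. Nickl. Consistency of Bayesian inference with Gaussian process priors in an elliptic inverse problem. *Inverse Problems* 36:085001, 2020.

[5] R. Nickl. *Bayesian Non-linear Statistical Inverse Problems*. EMS Press, 2023.

[6] G. Koers, B. Szabó and A. van der Vaart. Linear methods for non-linear inverse problems. arXiv:2411.19797.

[7] S. Wang. Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability. arXiv:2601.09007.

[8] M. Giordano and B. Szabó. On adaptive posterior contraction rates in Bayesian nonlinear statistical inverse problems. arXiv:2612.42746.

[9] M. Reiß and S. Wang. Work on minimax rates for the Darcy problem, 2026, as cited in [8, 10].

[10] Y. Liu, X. Chang and Q. Hu. Minimax estimation of linear functionals in the Darcy inverse problem. arXiv:2611.01290.

[11] R. Nickl and G. P. Paternain. On some information-theoretic aspects of non-linear statistical inverse problems. *Proc. ICM 2022*, vol. 7, 5516–5538.

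[12] K. O. Friedrichs. The identity of weak and strong extensions of differential operators. *Trans. Amer. Math. Soc.* 55:132–151, 1944.

[13] P. Constantin, W. E and E. S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. *Comm. Math. Phys.* 165:207–209, 1994.

[14] F. Monard, R. Nickl and G. P. Paternain. Consistent inversion of noisy non-Abelian X-ray transforms. *Comm. Pure Appl. Math.* 74:1045–1099, 2021.

[15] E. Giné and R. Nickl. Rates of contraction for posterior distributions in $L^r$-metrics, $1\le r\le\infty$. *Ann. Statist.* 39:2883–2911, 2011.

[16] E. Giné and R. Nickl. *Mathematical Foundations of Infinite-Dimensional Statistical Models*. Cambridge University Press, 2016.

[17] D. Gilbarg and N. S. Trudinger. *Elliptic Partial Differential Equations of Second Order*. Springer, 2001.

[18] J.-L. Lions and E. Magenes. *Non-Homogeneous Boundary Value Problems and Applications I*. Springer, 1972.

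[19] A. B. Tsybakov. *Introduction to Nonparametric Estimation*. Springer, 2009.
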